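\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,right=1in,left=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ntn}[theorem]{Notation}

\newenvironment{introthm}[1]{\begin{trivlist}
\item[\hskip\labelsep{\bfseries Theorem #1.}]\itshape}{\end{trivlist}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\MA}{\mathsf{MA}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
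\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\title{Curves of genus at most one, Smale's fifth problem and straight-line programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Diophantine equations, integer points on curves, Pell's equation, straight-line programs}
\subjclass[2020]{11Y50, 11D25, 11D41, 11G30, 68Q25}

\begin{document}

\begin{abstract}
We show that if a plane curve of genus at most one has an integer point, then it has one that is computed by a straight-line program of polynomial length. We use this to give a positive answer to Smale's fifth problem for these curves, and so for all cubic equations in two variables. Solvability lies in the class $\MA$, and can therefore be decided in polynomial space and exponential time. The proof writes integer points as polynomials in units, generates the units by repeated squaring, and removes the denominators inside the program.
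\end{abstract}

\maketitle

\section{Introduction}

Hilbert's tenth problem is undecidable, but equations in two variables are expected to behave much better. The fifth of Smale's problems \cite{Smale} makes this expectation quantitative. Let $f=\sum a_{ij}X^iY^j\in\Z[X,Y]$ have total degree $d\geq1$, and define its \emph{size} to be
\[
s=\sum_{i+j\leq d}\max(1,\log|a_{ij}|),
\]
where a zero coefficient contributes $1$. Smale asks whether one can decide if $f$ has a zero in $\Z^2$ in time $2^{s^c}$, for an absolute constant $c$. He also proposes a \emph{height bound hypothesis}: a curve of positive genus with an integer point has one with polynomially many digits.

Lagarias answered the question for $d\leq2$, and showed that solvability is then in $\mathsf{NP}$ \cite{Lagarias}. Beyond this, Baker's method bounds the solutions of Thue and superelliptic equations \cite{Baker68,Baker69}, the integer points on curves of genus one \cite{BakerCoates,Schmidt92}, and those on curves of genus zero with at least three points at infinity \cite{Poulakis}. The other curves of genus zero are treated in \cite{PV}. These results give decidability, but they allow solutions with exponentially many digits, so a direct search takes doubly exponential time. Lagarias points out that the known bounds do not appear to resolve Smale's problem even in genus zero \cite[Section 1.4]{Lagarias}. There the least solution really can have exponentially many digits. In genus one the height bound hypothesis is, as far as we know, unproved.

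We replace the number of digits by a different measure. Let $\tau(x,y)$ be the least number of additions, subtractions and multiplications needed to obtain $x$ and $y$ from $1$. For this measure, the analogue of the height bound hypothesis holds in both genus zero and genus one.

\begin{introthm}{\ref{program_thm}}
There is an absolute constant $c$ with the following property. Let $f\in\Z[X,Y]$ have size $s$, and suppose that one of the following holds:
\begin{enumerate}
\item Every irreducible component of $f=0$ over $\overline\Q$ has geometric genus at most one;
\item $f=F(X,Y)-a$, where $F$ is homogeneous and $a\in\Z$;
\item $f=Y^k-G(X)$, where $G$ has no repeated roots.
\end{enumerate}
If $f$ has a zero in $\Z^2$, then it has one with $\tau(x,y)\leq s^c$. If $f$ is absolutely irreducible of genus one, then every zero in $\Z^2$ satisfies this bound.
\end{introthm}

The degree of $f$ is not fixed, and the curve may be singular. A program for $(x,y)$ can be checked in randomised polynomial time, which gives the following.

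\begin{introthm}{\ref{smale_thm}}
For the polynomials in Theorem \ref{program_thm}, and in particular for all polynomials of degree at most three, the existence of a zero in $\Z^2$ is a problem in $\MA$. It can be decided in polynomial space, and in deterministic time $2^{s^{c'}}$ for an absolute constant $c'$.
\end{introthm}

This settles Smale's problem in genus zero and genus one. We also obtain the exponential time bound whenever $f$ has degree at most two in one of its variables (Corollary \ref{hyperelliptic_cor}). We do not settle the problem for arbitrary curves of higher genus. For Thue equations of fixed degree, the running time of the standard algorithms was analysed by Smart \cite{Smart}, and an exponential bound there is not our claim to novelty. We are not aware of an earlier polynomial bound on $\tau$, or of membership in $\MA$, even for the equations $Y^2=X^3+a$.

Our strategy has a parallel in Levine's description of the solutions to a quadratic equation in two variables as an EDT0L language \cite{Levine}. He writes each coordinate as a linear function of a solution to Pell's equation, divided by a constant. A grammar generates the numerator from the Pell recurrence, and the division is then carried out within the grammar. We do the same with straight-line programs in place of grammars, and with units of number fields in place of solutions to Pell's equation. An integer point turns out to be a sum of traces of polynomials in numbers that are units up to a controlled factor. Baker's bounds are too weak to allow us to write these numbers down, but strong enough to reach them in polynomially many squarings.

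Several of the ingredients are classical. The squaring step is a division-free form of the compact representations of \cite{Lagarias,BTW,Thiel}, which have also been used in computations of integer points \cite{Najman}. The passage from superelliptic equations to unit equations is due to Siegel \cite{Siegel}. The use of Riemann--Roch spaces with bounded heights goes back to \cite{BakerCoates,Schmidt91}. We prove the versions that we need, since they must be polynomial in the degree. The one deep result that we quote is the bound of Gy\H{o}ry and Yu for $S$-unit equations.

Section \ref{prelim_sec} contains the preliminaries. In Section \ref{division_sec} we show that straight-line programs can be divided by a constant, and in Section \ref{pell_sec} we construct programs for units. Section \ref{super_sec} deals with Thue and superelliptic equations. Section \ref{curves_sec} reduces curves of genus at most one to these cases, and contains the proofs of both theorems.

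\begin{ntn}
The following notation is used throughout.
\begin{enumerate}
\item For a number field $K$, we write $\OO_K$ for the ring of integers, $\Delta_K$ for the discriminant and $\Nm$ for the norm to $\Q$;
\item We write $h$ for the absolute logarithmic Weil height;
\item We put $\log^*t=\max(1,\log t)$.
\end{enumerate}
\end{ntn}

\section{Preliminaries}\label{prelim_sec}

\subsection{Straight-line programs}

\begin{dfn}
A \emph{straight-line program} of \emph{length} $\ell$ is a sequence of integers $g_0=1,g_1,\ldots,g_\ell$ in which each term after $g_0$ is the sum, difference or product of two earlier terms, possibly equal. It is specified by the list of operations. We write $\tau(a_1,\ldots,a_r)$ for the least length of a program containing $a_1,\ldots,a_r$.
\end{dfn}

Binary expansion gives $\tau(a)=O(\log(2+|a|))$. The terms of a program of length $\ell$ have absolute value at most $2^{2^\ell}$.

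A decision problem, possibly with a promise on its input, is in $\MA$ if it has a randomised polynomial-time verifier with two properties. Every positive instance has a witness of polynomial length that is always accepted. For a negative instance, every witness is rejected with probability at least $1/2$. Such problems can be decided in polynomial space, by trying all witnesses and all random choices.

\subsection{Small numbers}

We fix a parameter $s\geq2$, and call a quantity \emph{polynomially bounded} if it is at most $s^C$ for a constant $C$. In each statement below, the constants in the conclusion depend only on those in the hypotheses. When a hypothesis concerns a family of objects, one constant must serve for the whole family. Each of our proofs composes such statements a bounded number of times, so the final constants are absolute.

\begin{dfn}
An algebraic number is \emph{small} if its degree and its height are polynomially bounded. A number field is \emph{small} if it is generated by a small number. A polynomial in a bounded number of variables is \emph{small} if its degree is polynomially bounded and its coefficients are small elements of one small field.

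Let $\alpha$ lie in a small field. We say that $\alpha$ is
\begin{enumerate}
\item \emph{moderate} if $\log(2+h(\alpha))$ is polynomially bounded;
\item \emph{almost integral} if $m\alpha$ is an algebraic integer for some small positive integer $m$;
\item an \emph{almost unit} if $\alpha\neq0$ and both $\alpha$ and $\alpha^{-1}$ are almost integral.
\end{enumerate}
\end{dfn}

Thus a rational integer is small if it has polynomially many digits, and moderate if it has at most exponentially many. Non-zero small numbers are almost units. An almost integral number is small exactly when $\log(2+|\sigma\alpha|)$ is polynomially bounded for all complex embeddings $\sigma$. Within a small field, the moderate numbers are closed under the field operations, under evaluation of small polynomials, and under taking roots.

The next lemma collects standard consequences of the height inequalities in \cite[Chapter 1]{BG}. We will often use it without comment.

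\begin{lem}\label{small_lem}
Let $K$ be a small field.
\begin{enumerate}
\item Sums and products of polynomially many small polynomials over $K$ are small. So are determinants of polynomially bounded order with such entries, and in particular resultants. The remainder of one small polynomial on division by another, whose leading coefficient in the chosen variable is constant, is small.
\item Roots of non-zero small polynomials in one variable are small. A factor over $K$ of a non-zero small polynomial is small, once one of its coefficients is scaled to $1$.
\item A field of polynomially bounded degree that is generated by polynomially many small numbers is small. Subfields of $K$, and composita of a bounded number of small fields, are small.
\item We have $K=\Q(\theta)$ for a small algebraic integer $\theta$, and $\Delta_K$ is small. An element of $K$ is small if and only if its coordinates in the basis $1,\theta,\theta^2,\ldots$ are small. Every ideal of $\OO_K$ of small non-zero norm has a $\Z$-basis of small elements.
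\item Consider polynomially many linear equations in polynomially many unknowns. Suppose the coefficients of each equation are small and lie in a small field, which may depend on the equation. If the system has a solution over $K$, then it has a small one. If it is homogeneous, then its solutions over $K$ have a small basis.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows by bounding the coefficients at each place, and part (2) from Gelfond's inequality. For (3), if the field has degree $n$, then some combination of the generators with integer coefficients between $0$ and $n^2$ is a primitive element. A subfield is generated by the relative traces of the powers of a primitive element.

For (4), scale a small generator to make it integral. Its discriminant $\delta$ is small and divisible by $\Delta_K$. Coordinates are recovered from traces by Cramer's rule. An ideal of norm $N$ lies between $N\Z[\theta]$ and $\delta^{-1}\Z[\theta]$, so its Hermite normal form is small.

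For (5), suppose an equation has coefficients in a small field $L=\Q(\theta_L)$, which we may take to contain $K$. For unknowns in $K$, it is equivalent to the equations obtained by multiplying by $\theta_L^i$, for $0\leq i<[L:K]$, and applying $\Tr_{L/K}$. Now use Cramer's rule.
\end{proof}

\subsection{Results from number theory}

We use Minkowski's theorem in the following form.

\begin{lem}[{\cite[Chapter I, Theorem 5.3]{Neukirch}}]\label{minkowski_lem}
Let $\fa$ be a non-zero fractional ideal of a number field $K$. For each complex embedding $\sigma$, let $c_\sigma=c_{\bar\sigma}>0$. If $\prod_\sigma c_\sigma\geq|\Delta_K|^{1/2}\Nm\fa$, then there is a non-zero $\beta\in\fa$ with $|\sigma\beta|\leq c_\sigma$ for all $\sigma$.
\end{lem}

Let $K$ have degree $n$, class number $h_K$ and regulator $R_K$. Let $S$ be a set of $t$ places consisting of all the infinite places and at least one prime ideal. Write $R_S$ for the $S$-regulator, and $P_S$ for the largest norm of a prime ideal in $S$. We have
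\begin{equation}\label{regulator_eqn}
h_KR_K\leq|\Delta_K|^{1/2}(\log^*|\Delta_K|)^{n-1},\qquad
R_S\leq h_KR_K\prod_{\fp\in S}\log\Nm\fp;
\end{equation}
see \cite[Chapter 1]{EG}. The following is a weakened form of \cite[Theorem 1]{GY}.

\begin{theorem}[Gy\H{o}ry and Yu]\label{GY_thm}
There is an absolute constant $C$ such that, if $u$ and $1-u$ are $S$-units of $K$, then
\[
h(u)\leq(2nt)^{Ct}P_SR_S\log^*R_S.
\]
\end{theorem}

\section{`Dividing' straight-line programs by a constant}\label{division_sec}

Our programs have no division, but the formulae that we obtain for integer points will have denominators. In this section we remove them. The first lemma plays the part of the division lemma for EDT0L languages in \cite[Section 3]{Levine}.

\begin{lem}\label{division_lem}
If the positive integer $m$ divides $a$, then $\tau(a/m)=O((\tau(a)+1)\log(2m))$.
\end{lem}

\begin{proof}
Let $g_0,\ldots,g_\ell$ be a program containing $a$, and write $g_i=mg_i'+r_i$ with $0\leq r_i<m$. We compute the quotients $g_i'$ in turn, starting from $g_0'\in\{0,1\}$. If $g_i=g_j\pm g_k$, then
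\[
g_i'=g_j'\pm g_k'+\lfloor(r_j\pm r_k)/m\rfloor.
\]
If $g_i=g_jg_k$, then
\[
g_i'=mg_j'g_k'+r_kg_j'+r_jg_k'+\lfloor r_jr_k/m\rfloor.
\]
Each formula uses a bounded number of constants of absolute value at most $m$. Each constant can be built from $1$ in $O(\log(2m))$ steps. The quotient belonging to $a$ is $a/m$.
\end{proof}

Lemma \ref{division_lem} multiplies the length of a program, so we can only afford to apply it a bounded number of times in succession. We therefore carry a denominator along, and divide once at the end.

\begin{dfn}
Let $K=\Q(\theta)$ be as in Lemma \ref{small_lem}(4). An element $\alpha\in K$ is \emph{short} if, for some small positive integer $m$, the coordinates of $m\alpha$ in the basis $1,\theta,\theta^2,\ldots$ are integers with polynomially bounded $\tau$.
\end{dfn}

A $\Q$-linear map with a small matrix sends short elements to short elements. This applies to changes of basis, and to the inclusion and the trace between small fields $K\subseteq L$. Since $[L:K]^{-1}\Tr_{L/K}$ is the identity on $K$, being short depends neither on $\theta$ nor on the small field in which we view $\alpha$.

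\begin{lem}\label{short_lem}
Let $K\subseteq L$ be small fields.
\begin{enumerate}
\item Small elements of $K$ are short, as are sums and products of polynomially many short elements of $K$;
\item If $\alpha\in L$ is short, then so are $\Tr_{L/K}\alpha$ and $\Nm_{L/K}\alpha$;
\item If $a\in\Z$ is short, then $\tau(a)$ is polynomially bounded.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $\Z[\theta]$ has small integer structure constants, so one ring operation in it costs polynomially many operations on coordinates. Polynomially many short elements have a small common denominator $m$, and a product of $r$ of them has denominator $m^r$. This gives (1).

We have already dealt with the trace. The norm is the determinant over $K$ of multiplication by $\alpha$. In a power basis for $L/K$ generated by a small element, this matrix has short entries. After clearing a common denominator, we compute the determinant with polynomially many ring operations by Berkowitz's algorithm \cite{Berkowitz}. Finally, (3) is Lemma \ref{division_lem}.
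\end{proof}

\section{Pell's equation and units}\label{pell_sec}

The aim of this section is to show that moderate almost units are short. We begin with a case in which the program can be seen directly.

\begin{ex}
Consider $X^2-5^{2n+1}Y^2=-1$. The coordinate $X$ of every solution has exponentially many digits in $n$ \cite[Section 1.1]{Lagarias}. Write
\[
(2+\sqrt5)^{5^n}=x+z\sqrt5.
\]
Raising to the fifth power costs a bounded number of operations on coordinates, so $\tau(x,z)=O(n)$. It also multiplies the coefficient of $\sqrt5$ by a multiple of $5$. Hence $(x,z/5^n)$ is an integer solution, and Lemma \ref{division_lem} gives $\tau(x,z/5^n)=O(n^2)$.
\end{ex}

In general the fundamental units are themselves too large to write down, so there is no small unit from which to start. Instead we correct by a small factor after each squaring, as in \cite{Lagarias,BTW,Thiel}. These factors have denominators. We avoid them by taking coordinates in a different ideal at each step.

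\begin{proposition}\label{unit_prop}
A moderate almost unit in a small field is short.
\end{proposition}

\begin{proof}
Let $\alpha$ be the almost unit, let $K$ be the field, and write $n=[K:\Q]$ and $\Delta=|\Delta_K|$. After multiplying by a small integer, we may assume $\alpha\in\OO_K$. Then $\Nm\alpha$ is small, because $\alpha^{-1}$ is almost integral. For each complex embedding $\sigma$, put
\[
\lambda_\sigma=\log|\sigma\alpha|-\tfrac1n\log|\Nm\alpha|.
\]
These numbers sum to zero. As $\alpha$ is moderate, there is a polynomially bounded $k$ such that $|\lambda_\sigma|\leq2^k$ for all $\sigma$.

For $0\leq i\leq k$, Lemma \ref{minkowski_lem} provides a non-zero $\beta_i\in\OO_K$ with
\[
|\sigma\beta_i|\leq\Delta^{1/2n}\exp(2^{i-k}\lambda_\sigma)\qquad\text{for all }\sigma.
\]
Thus $1\leq|\Nm\beta_i|\leq\Delta^{1/2}$. Dividing the norm by the other conjugates gives
\[
|\sigma\beta_i|\geq\Delta^{-1/2}\exp(2^{i-k}\lambda_\sigma).
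\]
Let $\gamma_i=\beta_{i+1}/\beta_i^2$ for $i<k$. The conjugates of $\gamma_i$ have absolute value at most $\Delta^2$, and $(\Nm\beta_i)^2\gamma_i$ is integral. So $\gamma_i$ is small. In the same way, $\beta_0$ and $\alpha/\beta_k$ are small.

The ideal $\fb_i=\beta_i\OO_K$ has norm at most $\Delta^{1/2}$, so we can fix a small $\Z$-basis for it. All of these bounds are independent of $i$. Since $\fb_{i+1}=\gamma_i\fb_i^2$, the formula $(\xi,\eta)\mapsto\gamma_i\xi\eta$ defines a bilinear map
\[
\fb_i\times\fb_i\longrightarrow\fb_{i+1}.
\]
Its structure constants in the chosen bases are small integers, and it sends $(\beta_i,\beta_i)$ to $\beta_{i+1}$. Hence the coordinates of $\beta_{i+1}$ in $\fb_{i+1}$ are obtained from those of $\beta_i$ in $\fb_i$ by polynomially many additions, subtractions and multiplications.

The coordinates of $\beta_0$ are small. Concatenating the $k$ steps gives a program of polynomially bounded length for the coordinates of $\beta_k$. So $\beta_k$ is short, and therefore so is $\alpha=(\alpha/\beta_k)\beta_k$.
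\end{proof}

Baker's method supplies exactly the hypothesis that this proposition requires.

\begin{lem}\label{unit_eqn_lem}
If $u$ and $1-u$ are almost units in a small field, then $u$ is moderate.
\end{lem}

\begin{proof}
Let $K$ be the field and $n$ its degree. Choose a small $m\geq2$ that clears the denominators of $u^{\pm1}$ and $(1-u)^{\pm1}$. Let $S$ consist of the infinite places and the primes dividing $m$. Then $|S|\leq n(1+\log_2m)$ and $P_S\leq m^n$. By \eqref{regulator_eqn}, $\log^*R_S$ is polynomially bounded. The result follows from Theorem \ref{GY_thm}.
\end{proof}

\section{Thue and superelliptic equations}\label{super_sec}

We now follow the classical reductions to unit equations. In each case we check that the unknowns can be recovered from almost units without dividing by anything large.

\begin{proposition}\label{thue_prop}
Let $F\in\Z[X,Y]$ be a small homogeneous polynomial with at least three pairwise non-proportional linear factors over $\overline\Q$, and let $a\neq0$ be a small integer. If $x,y\in\Z$ and $F(x,y)=a$, then $x$ and $y$ are short.
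\end{proposition}

\begin{proof}
Choose three such factors $\ell_1,\ell_2,\ell_3$, small and defined over one small field, and put $\pi_i=\ell_i(x,y)$. Both $\pi_i$ and $(F/\ell_i)(x,y)=a/\pi_i$ are almost integral, so $\pi_i$ is an almost unit. There are non-zero small $\alpha,\beta$ with $\ell_3=\alpha\ell_1+\beta\ell_2$. By Lemma \ref{unit_eqn_lem}, $\pi_1/\pi_3$ and $\pi_2/\pi_3$ are moderate.

Now $x$ and $y$ are linear combinations of $\pi_1$ and $\pi_2$ with small coefficients. So $x/\pi_3$ and $y/\pi_3$ are moderate, and hence so is $\pi_3^{\deg F}=a/F(x/\pi_3,y/\pi_3)$. Thus every $\pi_i$ is moderate. Proposition \ref{unit_prop} shows that they are short, and the result follows.
\end{proof}

For superelliptic equations we must adjoin roots of large numbers. The next lemma shows that the resulting fields are still small.

\begin{lem}\label{kummer_lem}
Let $K$ be a small field, $k$ a polynomially bounded positive integer, and $m$ a small positive integer. Suppose $\alpha\in K^*$ satisfies $k\mid\ord_\fp\alpha$ for all primes $\fp\nmid m$. Then $\alpha=\delta\xi^k$ for some $\delta,\xi\in K^*$ with $\delta$ small.
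\end{lem}

\begin{proof}
Let $n=[K:\Q]$. Write $\alpha\OO_K=\fa\fb^k$, where every exponent in the factorisation of $\fa$ lies in $\{0,\ldots,k-1\}$. Then $\fa$ divides $m^k$, so $\Nm\fa$ is small. Define $T>0$ by $T^n=|\Delta_K|^{1/2}(\Nm\fa)^{1/k}$. The numbers $c_\sigma=T|\sigma\alpha|^{-1/k}$ have product $|\Delta_K|^{1/2}\Nm\fb^{-1}$. By Lemma \ref{minkowski_lem}, some non-zero $\eta\in\fb^{-1}$ satisfies $|\sigma\eta|\leq c_\sigma$ for all $\sigma$. Then $\delta=\alpha\eta^k$ is integral, and its conjugates have absolute value at most $T^k$. Take $\xi=\eta^{-1}$.
\end{proof}

\begin{proposition}\label{super_prop}
Let $K$ be a small field, let $k\geq2$ be polynomially bounded, and let $G\in K[Z]$ be small and without repeated roots. Suppose $\deg G\geq2$, and $\deg G\geq3$ if $k=2$. If $z,w\in K$ satisfy $w^k=G(z)$ and $z$ is almost integral, then $z$ and $w$ are short.
\end{proposition}

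\begin{proof}
If $w=0$ then $z$ is small, so assume $w\neq0$. Let $e$ be a root of $G$, and write $G=(Z-e)G_e$ over the small field $K(e)$. Choose a small $m$ that clears the denominators of $z$, $e$, $G_e(e)^{-1}$ and the coefficients of $G_e$. Let $\fp\nmid m$ be a prime of $K(e)$. Then $\ord_\fp(z-e)\geq0$. If this valuation is positive, then $G_e(z)\equiv G_e(e)$ is a unit at $\fp$, and so $\ord_\fp(z-e)=k\ord_\fp w$. Lemma \ref{kummer_lem} gives
\[
z-e=\delta_e\xi_e^k,\qquad\delta_e,\xi_e\in K(e),
\]
with $\delta_e$ small. Fix a $k$th root of $\delta_e$ and put $\rho_e=\delta_e^{1/k}\xi_e$. This number is almost integral, and any three of the $\rho_e$ lie in a small field together with the $k$th roots of unity.

We claim that each $\rho_e$ is short. Write $e_1=e$, choose further distinct roots $e_2$ and, if $k=2$, $e_3$, and abbreviate $\rho_{e_i}$ to $\rho_i$.

Case 1: $k=2$.\\
For $i\neq j$ we have $(\rho_i-\rho_j)(\rho_i+\rho_j)=e_j-e_i$, so both factors are almost units. Put
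\[
u=\frac{\rho_1-\rho_2}{\rho_1-\rho_3},\qquad u'=\frac{\rho_1+\rho_2}{\rho_1-\rho_3},
\qquad\text{so that}\qquad
1-u=\frac{\rho_2-\rho_3}{\rho_1-\rho_3},\qquad 1-u'=-\frac{\rho_2+\rho_3}{\rho_1-\rho_3}.
\]
By Lemma \ref{unit_eqn_lem}, $u$ and $u'$ are moderate. As $(\rho_1-\rho_3)^2=(e_2-e_1)/(uu')$, the number $\rho_1-\rho_3$ is moderate, and hence so is $\rho_1+\rho_3$. Both are short by Proposition \ref{unit_prop}, and $\rho_1$ is half their sum.

Case 2: $k\geq3$.\\
Let $\zeta$ be a primitive $k$th root of unity, and put $\pi_j=\rho_1-\zeta^j\rho_2$ for $0\leq j<k$. These numbers are almost integral with product $e_2-e_1$, so they are almost units. We have
\[
\zeta\pi_0+\pi_2=(1+\zeta)\pi_1,\qquad1+\zeta\neq0.
\]
By Lemma \ref{unit_eqn_lem}, $\pi_0/\pi_1$ is moderate, and hence so is $\rho_2/\rho_1$. The identity $\rho_1^k(1-(\rho_2/\rho_1)^k)=e_2-e_1$ now shows that $\rho_1$ and $\rho_2$ are moderate. So $\pi_0$ and $\pi_1$ are short by Proposition \ref{unit_prop}, and therefore so is $\rho_1=(\pi_1-\zeta\pi_0)/(1-\zeta)$.

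This proves the claim. It follows that every $\xi_e$ is short, and that $z=e+\delta_e\xi_e^k$ is short.

It remains to consider $w$. Let $e$ run through one root of each irreducible factor of $G$ over $K$, and let $b$ be the leading coefficient of $G$. The number $\xi=\prod_e\Nm_{K(e)/K}\xi_e$ is short by Lemma \ref{short_lem}, and
\[
(w/\xi)^k=b\prod_e\Nm_{K(e)/K}\delta_e.
\]
The right-hand side is small, so $w/\xi$ is small and $w$ is short.
\end{proof}

\section{From plane curves to unit equations}\label{curves_sec}

In this section we treat arbitrary plane models of genus at most one. We first show that the functions we need on the curve are small. We then express the coordinates in terms of functions of degree at most two, to which the previous sections apply.

\begin{ntn}\label{curve_ntn}
Until Theorem \ref{program_thm}, let $f\in\Z[X,Y]$ be small and absolutely irreducible of total degree $d$, with a non-zero coefficient of $Y^d$.
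\begin{enumerate}
\item We put $D(X)=\Res_Y(f,f_Y)$, which is non-zero and small. Subscripts $X$, $Y$, $T$ denote partial derivatives;
\item We write $\CC$ for the smooth projective model of $f=0$, and $x,y$ for the coordinate functions;
\item We write $\Sigma\subseteq\CC(\overline\Q)$ for the set of poles of $x$, and also for the sum of these points;
\item For a divisor $E$ defined over $K$, we write $\LL_K(E)$ for the space of $g\in K(\CC)$ with $g=0$ or $\operatorname{div}g\geq-E$;
\item We fix a zero $(x_0,y_0)\in\Z^2$ of $f$ with $D(x_0)\neq0$. It is non-singular, and so determines a point $P\in\CC(\Q)\setminus\Sigma$.
\end{enumerate}
\end{ntn}

The function $y$ is integral over $\Q[x]$, and $y/x$ is integral over $\Q[1/x]$. Hence $x,y\in\LL_\Q(d\Sigma)$.

Let $p\in\CC(\overline\Q)$ lie over a root $a$ of $D$, or belong to $\Sigma$. Let $e\leq d$ be the ramification index of $x$ at $p$. Choose a formal parameter $t$ at $p$ with $x=a+t^e$, or $x=t^{-e}$, respectively.

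\begin{lem}\label{puiseux_lem}
There is a small field containing all the coefficients of the expansions of $x$ and $y$ in $t$, and $p$ is defined over this field. For polynomially bounded $k$, the coefficient of $t^k$ in $y$ is small.
\end{lem}

\begin{proof}
If $p\notin\Sigma$, put $\varphi=y$ and $\Phi(T,Y)=f(a+T^e,Y)$. If $p\in\Sigma$, put $\varphi=t^ey$, $\Phi(T,Y)=T^{ed}f(T^{-e},T^{-e}Y)$ and $a=0$. In both cases $\varphi$ is a power series with $\Phi(t,\varphi)=0$. The polynomial $\Phi$ is small over $\Q(a)$. As a polynomial in $Y$, it has degree $d$, constant leading coefficient and non-zero discriminant.

The number $\varphi(0)$ is a root of $\Phi(0,Y)$, so it is small. Let $\partial=\Phi_Y\,\partial/\partial T-\Phi_T\,\partial/\partial Y$. Implicit differentiation gives
\[
\varphi^{(k)}=\frac{\Psi_k(t,\varphi)}{\Phi_Y(t,\varphi)^{2k-1}},\qquad
\Psi_1=-\Phi_T,\qquad
\Psi_{k+1}=\Phi_Y\,\partial\Psi_k-(2k-1)\Psi_k\,\partial\Phi_Y.
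\]
This recurrence is linear in $\Psi_k$. Each step therefore adds a polynomially bounded amount to the degree and to the height of the coefficient vector, so $\Psi_k$ is small for polynomially bounded $k$. Thus
\[
R(T,Z)=\Res_Y\bigl(\Phi,\ \Phi_Y^{2k-1}Z-\Psi_k\bigr)
\]
is small. It is non-zero because $\Phi$ and $\Phi_Y$ have no common root, and $R(t,\varphi^{(k)})=0$. Divide $R$ by the largest possible power of $T$ and set $T=0$. We obtain a non-zero small polynomial with root $\varphi^{(k)}(0)$. This proves the last assertion.

The conjugates of $\varphi$ over $\Q(a)$ are roots of $\Phi(t,Y)$, so its coefficients generate an extension of $\Q(a)$ of degree at most $d$. Two distinct roots cannot agree beyond the order given by the degree of the discriminant of $\Phi$. Hence this extension is generated by polynomially many initial coefficients, and is small. An automorphism that fixes the expansions of $x$ and $y$ fixes the valuation that they define, and so fixes $p$.
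\end{proof}

\begin{dfn}
Let $K$ be a small field. A function in $K(\CC)$ is \emph{small} if it equals $A(x,y)/D(x)^j$, where $A\in K[X,Y]$ is small and $j$ is polynomially bounded.
\end{dfn}

Sums and products of polynomially many small functions over $K$ are small. So are their conjugates, and their traces to subfields of $K$.

\begin{lem}\label{function_lem}
Let $K$ be a small field.
\begin{enumerate}
\item If $E$ is a divisor defined over $K$, supported on $\Sigma$ and with polynomially bounded coefficients, then $\LL_K(E)$ has a basis of small functions.
\item If a small function over $K$ is a $K$-linear combination of polynomially many small functions over $K$, then the coefficients can be chosen small.
\item If $g\in K(\CC)$ is small and has no poles outside $\Sigma$, then $g(P)$ is almost integral.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose a polynomially bounded $N\geq0$ with $E\leq N\Sigma$, and let $g\in\LL_K(E)$. Write $g=\sum_{j<d}g_j(x)y^j$. The trace of $gy^i$ to $K(x)$ is a polynomial of degree at most $N+i$. The matrix of traces of $y^{i+j}$, for $0\leq i,j<d$, has polynomial entries of degree at most $2d$, and its determinant is a non-zero constant multiple of $D$. By Cramer's rule, $g=A(x,y)/D(x)$ with $\deg_YA<d$ and $\deg_XA\leq N+2d^2$.

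Conversely, a function of this form lies in $\LL_K(E)$ exactly when
\[
\ord_pA(x,y)\geq\ord_pD(x)-E_p
\]
at each point $p$ that lies in $\Sigma$ or over a root of $D$, where $E_p$ is the coefficient of $p$ in $E$. These conditions amount to polynomially many linear equations in the coefficients of $A$. By Lemma \ref{puiseux_lem}, each equation has small coefficients in a small field. Apply Lemma \ref{small_lem}(5).

For (2), clear the powers of $D$, reduce the numerators modulo $f$, and compare coefficients. This again gives a system as in Lemma \ref{small_lem}(5).

For (3), write $g=A/D^j$. The characteristic polynomial $\chi(x,Z)$ of $g$ over $K(x)$ is monic in $Z$, and has coefficients in $K[x]$ because $g$ is integral over $K[x]$. Up to a small constant it equals $D^{-jd}\Res_Y(f,D^jZ-A)$, so it is small. Let $m$ be a small common denominator of its coefficients. Since $x_0\in\Z$, the number $mg(P)$ is a root of the monic polynomial $m^d\chi(x_0,Z/m)$, whose coefficients are algebraic integers.
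\end{proof}

The field over which all the points of $\Sigma$ are defined can have degree $d!$, which is too large. We use traces in order to work with only two of these points at a time.

\begin{lem}\label{trace_lem}
Suppose $\CC$ has genus at most one, and fix $p\in\Sigma$. Suppose that for each $q\in\Sigma$, every small function in $\LL_{\Q(p,q)}(dp+dq)$ takes a short value at $P$. Then $x_0$ and $y_0$ are short.
\end{lem}

\begin{proof}
Put $K=\Q(p)$ and $K_q=\Q(p,q)$. These fields are small by Lemma \ref{puiseux_lem}. Let $g$ be $x$ or $y$, and let $q\neq p$. By the Riemann--Roch theorem,
\[
\dim\LL_{K_q}(dp+dq)-\dim\LL_{K_q}(dp)=d.
\]
So every polar part of order at most $d$ at $q$ is realised, and there is $g_q\in\LL_{K_q}(dp+dq)$ such that $g-g_q$ is regular at $q$. The embeddings of $K_q$ over $K$ send $q$ to distinct points. Hence $\Tr_{K_q/K}g_q$ has the same polar part as $g$ at every conjugate of $q$ over $K$, and its only other possible pole is $p$. Letting $q$ run through representatives of the conjugacy classes in $\Sigma\setminus\{p\}$, we find that
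\[
g-\sum_q\Tr_{K_q/K}g_q\in\LL_K(dp).
\]

For each $q\in\Sigma$, including $p$, choose a small generator $\theta_q$ of $K_q$ and a small basis of $\LL_{K_q}(dp+dq)$. We have shown that $g$ lies in the $K$-span of the small functions $\Tr_{K_q/K}(\theta_q^ib)$, where $b$ is a basis element and $0\leq i<[K_q:K]$. By Lemma \ref{function_lem}(2), the coefficients can be taken small. Since $P$ is rational, the value of such a function at $P$ is $\Tr_{K_q/K}(\theta_q^ib(P))$. This is short by hypothesis and Lemma \ref{short_lem}. Hence $g(P)$ is short.
\end{proof}

We can now deal with genus one.

\begin{proposition}\label{genus_one_prop}
If $\CC$ has genus one, then $x_0$ and $y_0$ are short.
\end{proposition}

\begin{proof}
Let $p,q\in\Sigma$, possibly equal, and put $K=\Q(p,q)$ and $E=p+q$. For $j\geq1$ the space $\LL_K(jE)$ has dimension $2j$. Choose a non-constant small $z\in\LL_K(E)$. As $\CC$ has no function of degree one, the divisor of poles of $z$ is $E$. Choose a small $w_0\in\LL_K(2E)$ outside the span of $1,z,z^2$. Then $w_0\notin K(z)$, and so $K(\CC)=K(z,w_0)$.

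The eight functions $1,z,\ldots,z^4,w_0,zw_0,z^2w_0$ are independent, and hence form a basis of $\LL_K(4E)$. By Lemma \ref{function_lem}(2),
\[
w_0^2=H(z)w_0+G_0(z)
\]
for small $H,G_0\in K[Z]$ of degrees at most $2$ and $4$. Put $w=w_0-H(z)/2$. Then $w^2=G(z)$ for a small $G$ of degree at most $4$. Since the genus is one, $G$ has degree $3$ or $4$ and no repeated roots.

By Lemma \ref{function_lem}(3), $z(P)$ is almost integral. Proposition \ref{super_prop} then shows that $z(P)$ and $w(P)$ are short. The functions $z^i$ for $0\leq i\leq d$ and $z^iw$ for $0\leq i\leq d-2$ form a basis of $\LL_K(dE)$. By Lemmas \ref{function_lem}(2) and \ref{short_lem}, every small function in this space takes a short value at $P$. Now apply Lemma \ref{trace_lem}.
\end{proof}

In genus zero there may be infinitely many integer points, so we may have to replace $P$ by another one. When there are two points at infinity, we do this by moving along a Pell orbit.

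\begin{proposition}\label{genus_zero_prop}
If $\CC$ has genus zero, then $f$ has a zero in $\Z^2$ with short coordinates.
\end{proposition}

\begin{proof}
We first make an observation about distinct points $p,q\in\Sigma$. Over $\Q(p,q)$, choose non-zero small functions $u\in\LL(p-q)$ and $u'\in\LL(q-p)$. Then $u$ has divisor $q-p$, and $uu'$ is a non-zero constant, which is small by Lemma \ref{function_lem}(2). So $u^{-1}$ is small, and $u(P)$ is an almost unit by Lemma \ref{function_lem}(3). The powers $u^i$ with $|i|\leq d$ span $\LL(dp+dq)$, and those with $0\leq i\leq2d$ span $\LL(2dp)$.

Case 1: $|\Sigma|\geq3$.\\
Let $p,q,r\in\Sigma$ be distinct. Take $u$ and $v$ as above, with divisors $q-p$ and $r-p$. Over $\Q(p,q,r)$ they form a basis of $\LL(p)$, so $\alpha u+\beta v=1$ for some non-zero small $\alpha$ and $\beta$. By Lemma \ref{unit_eqn_lem}, $u(P)$ is moderate. By Proposition \ref{unit_prop}, $u(P)$ and $u(P)^{-1}$ are short. Hence every small function in $\LL(dp+dq)$ or $\LL(2dp)$ takes a short value at $P$. Lemma \ref{trace_lem} shows that $x_0$ and $y_0$ are short.

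Case 2: $\Sigma=\{p,q\}$ with $p\neq q$.\\
The field $K=\Q(p,q)=\Q(p)$ has degree at most two. With $u$ as above, we have $x=U(u)$ and $y=V(u)$, where $U$ and $V$ are Laurent polynomials over $K$ with small coefficients and exponents between $-d$ and $d$. Put $u_0=u(P)$. If $K$ is $\Q$ or imaginary quadratic, then the almost unit $u_0$ has small norm and its conjugates have equal absolute value. So it is small, and so are $x_0$ and $y_0$.

Suppose $K$ is real quadratic, with non-trivial automorphism $\sigma$. Then $\sigma$ swaps $p$ and $q$, so $\nu=uu^\sigma$ is a non-zero small rational constant, and $\Nm u_0=\nu$. Conversely, let $u_1\in K$ have norm $\nu$, and let $P_1\in\CC(K)$ be the point at which $u=u_1$. Then
\[
u(\sigma P_1)=\sigma(u^\sigma(P_1))=\sigma(\nu/u_1)=u_1.
\]
As $u$ has degree one, $P_1$ is rational. Thus $U(u_1)$ and $V(u_1)$ are rational.

Choose a small positive integer $M$ that clears the denominator of every term of $U(u_0)$ and $V(u_0)$. Raising the square of the fundamental unit to the power $|(\OO_K/M)^*|$ gives a unit $\varepsilon>1$ with
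\[
\Nm\varepsilon=1,\qquad\varepsilon\equiv1\pmod{M},\qquad\log\varepsilon\leq2M^2R_K.
\]
By \eqref{regulator_eqn}, $\varepsilon$ is moderate. Choose $j\in\Z$ such that $u_1=u_0\varepsilon^j$ satisfies $1\leq|u_1|<\varepsilon$. Then $U(u_1)-x_0$ and $V(u_1)-y_0$ lie in $\OO_K$. They are also rational, so $(U(u_1),V(u_1))$ is a zero of $f$ in $\Z^2$. Since $u_1$ is an almost unit of norm $\nu$, the bounds on $|u_1|$ show that it is moderate. By Proposition \ref{unit_prop}, $u_1$ and $u_1^{-1}$ are short, and hence so is this zero.

Case 3: $\Sigma=\{p\}$.\\
The point $p$ is rational. Choose a non-constant small $u\in\LL_\Q(p)$. By Lemma \ref{function_lem}(3), after multiplying $u$ by a small integer we may assume $u(P)\in\Z$. We have $x=U(u)$ and $y=V(u)$ for small $U,V\in\Q[T]$. Let $M$ be a small common denominator of their coefficients, and let $u_1\in\{0,\ldots,M-1\}$ be congruent to $u(P)$ modulo $M$. Then $(U(u_1),V(u_1))$ is a small zero of $f$ in $\Z^2$.
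\end{proof}

We now drop the assumptions of Notation \ref{curve_ntn}, and prove the main theorems.

\begin{theorem}\label{program_thm}
There is an absolute constant $c$ with the following property. Let $f\in\Z[X,Y]$ have size $s$, and suppose that one of the following holds:
\begin{enumerate}
\item Every irreducible component of $f=0$ over $\overline\Q$ has geometric genus at most one;
\item $f=F(X,Y)-a$, where $F$ is homogeneous and $a\in\Z$;
\item $f=Y^k-G(X)$, where $G$ has no repeated roots.
\end{enumerate}
If $f$ has a zero in $\Z^2$, then it has one with $\tau(x,y)\leq s^c$. If $f$ is absolutely irreducible of genus one, then every zero in $\Z^2$ satisfies this bound.
\end{theorem}

\begin{proof}
The polynomial $f$ is small with respect to its size. By Lemma \ref{short_lem}(3), it is enough to find a zero with short coordinates. Let $(x_0,y_0)$ be a zero in $\Z^2$.

Suppose (1) holds. Replace $f$ by an irreducible factor in $\Z[X,Y]$ that vanishes at $(x_0,y_0)$. This factor is small; let $d$ be its degree. For some $b\in\{0,\ldots,d\}$, the coefficient of $Y^d$ in $f(X+bY,Y)$ is non-zero. This substitution is invertible over $\Z$ and preserves shortness and genus, so we may assume that the coefficient of $Y^d$ in $f$ is non-zero. Put $D=\Res_Y(f,f_Y)\neq0$.

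If $D(x_0)=0$, then $x_0$ is small. So is $y_0$, as it is a root of $f(x_0,Y)$. If $D(x_0)\neq0$, then the point is non-singular. A rational zero lies on all the conjugate components of $f=0$, so there is only one component. We are therefore in the situation of Notation \ref{curve_ntn}, and Propositions \ref{genus_one_prop} and \ref{genus_zero_prop} apply. In genus one the zero $(x_0,y_0)$ is never replaced, which proves the last assertion.

Suppose (2) holds. If $a=0$, or $F$ has at most two distinct linear factors, then every component has genus zero and (1) holds. Otherwise use Proposition \ref{thue_prop}.

Suppose (3) holds. If $k=1$, or $\deg G\leq1$, or $k=\deg G=2$, then (1) holds. Otherwise use Proposition \ref{super_prop} with $K=\Q$.
\end{proof}

\begin{theorem}\label{smale_thm}
For the polynomials in Theorem \ref{program_thm}, and in particular for all polynomials of degree at most three, the existence of a zero in $\Z^2$ is a problem in $\MA$. It can be decided in polynomial space, and in deterministic time $2^{s^{c'}}$ for an absolute constant $c'$.
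\end{theorem}

\begin{proof}
A witness is a program of length at most $s^c$ with two marked terms $x$ and $y$. Extend it to a program of polynomially bounded length $\ell\geq10$ ending in $f(x,y)$. We test whether this number vanishes by the method of Sch\"onhage \cite{Schonhage}: run the program modulo a random integer in $\{1,\ldots,4^\ell\}$.

If $f(x,y)=0$, the result is always zero. Otherwise $f(x,y)$ has at most $2^\ell$ prime factors. By Chebyshev's estimate, the random modulus is a prime not dividing $f(x,y)$ with probability $\Omega(1/\ell)$. So $O(\ell)$ repetitions detect a non-zero value with probability at least $1/2$. By Theorem \ref{program_thm}, the problem is in $\MA$, and hence can be decided in polynomial space.

For the time bound, there are $2^{O(s^c\log s)}$ witnesses. The corresponding programs involve integers with $O(2^\ell)$ digits, so we can run all of them exactly. Finally, a plane curve of degree at most three has only components of genus at most one.
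\end{proof}

\begin{rmk}
This algorithm does no computation with curves or number fields; these are only used to prove that it is correct. A positive answer from the deterministic version is correct for every $f$. For an absolutely irreducible curve of genus one, it lists all the integer points. Extending Theorem \ref{program_thm} to all $f$ would answer Smale's problem in full.
\end{rmk}

For the time bound alone, it is enough that one coordinate is short. This gives a further class of curves of unbounded genus.

\begin{cor}\label{hyperelliptic_cor}
For $f\in\Z[X,Y]$ of size $s$ with $\deg_Yf\leq2$, the existence of a zero in $\Z^2$ can be decided in time $2^{s^{c''}}$, for an absolute constant $c''$.
\end{cor}

\begin{proof}
We claim that if $f$ has a zero in $\Z^2$, then it has one whose first coordinate is short. Let $f_1\in\Z[X,Y]$ be an irreducible factor that vanishes at an integer point $(x_0,y_0)$. If all components of $f_1=0$ have genus at most one, then Theorem \ref{program_thm} applies to $f_1$.

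Otherwise $f_1=A_2(X)Y^2+A_1(X)Y+A_0(X)$ with $A_2\neq0$. Moreover $A_1^2-4A_0A_2=B^2G$, where $B,G\in\Q[X]$ are non-zero and small, and $G$ has degree at least five and no repeated roots. If $B(x_0)=0$, then $x_0$ is small. If not, then
\[
w=\frac{2A_2(x_0)y_0+A_1(x_0)}{B(x_0)}
\]
satisfies $w^2=G(x_0)$, and $x_0$ is short by Proposition \ref{super_prop}. This proves the claim.

It now suffices to list all integers $x$ with $\tau(x)$ below the resulting polynomial bound, and to solve $f(x,Y)=0$ exactly for each of them.
\end{proof}

\end{document}
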